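# Primality and Modular Powering in Catalytic Logspace

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that primality testing, inversion modulo a prime, and powering modulo a prime are in catalytic logspace (CL), with all numbers written in binary. So is powering modulo an arbitrary integer, provided the base is small or its inverse is given. None of these problems is known to be in randomized NC or in polylogarithmic space. It follows that CL ⊄ NC unless the Rivest–Shamir–Wagner time-lock puzzle can be solved in polylogarithmic depth. The proof adapts the in-place coding idea of Marcussen, Pyne and Rubinfeld, with Euclid's algorithm as the coder.

## 1. Introduction

A catalytic logspace machine [BCKLS14] has a read-only input of length $n$, a work tape of $O(\log n)$ bits, and a *catalytic tape* of $\mathrm{poly}(n)$ bits. The catalytic tape starts with arbitrary contents and must be restored at the end.

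We ask whether such a machine can test primality and compute modular inverses and powers. The usual algorithms for these problems pass through a long sequence of large intermediate values, and the machine has no clean space for even one of them.

### Previous results

**Number theory.** Primality is in P [AKS04]. Whether modular inversion and modular powering are in NC is a long-standing open problem [GHR95]. NC algorithms for powering are known in small characteristic [FT88] and for moduli with only small prime factors [vzG87]. For general moduli, polylogarithmic depth is known only with subexponential size [AK88]. We know of no earlier algorithm for these three problems that uses polylogarithmic clean space, with or without a catalytic tape.

**Catalytic space.** Buhrman et al. [BCKLS14] proved that uniform $\mathrm{TC}^1\subseteq \mathrm{CL}\subseteq \mathrm{ZPP}$. The first inclusion gives modular powering for exponents of $O(\log^2 n)$ bits. Their register program for $x^e$, and its recent improvement [Vin26], use $\Theta(e)$ registers.

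Later work placed the following problems in CL:

- bipartite matching [AM25], linear matroid intersection [AAV26] and general matching [CDKMS26];
- lossy coding for narrow, shallow circuits [CGMPS25];
- spectral sparsification [MPR26].

All of these have randomized NC algorithms. It has been conjectured that CL ⊆ NC; see [AM25, Question 5]. Bipartite matching was proposed there as a barrier to the conjecture, but it has since been placed in NC [CGGRT26]. The conjecture is known to fail relative to an oracle [CGMPS25].

### New results

**Theorem 1.** The following problems are in CL. The algorithms are uniform and deterministic, and can be made to run in polynomial time on every catalytic tape.

- **(a)** Given $N$, decide whether $N$ is prime.
- **(b)** Given a prime $p$ and $a\not\equiv0\pmod p$, compute $a^{-1}\bmod p$.
- **(c)** Given a prime $p$, a square integer matrix $A$ and $e\ge 0$, compute $A^e\bmod p$.
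- **(d)** Given any $N\ge2$, $e\ge0$, and $a,a'$ with $aa'\equiv1\pmod N$, compute $a^e\bmod N$.
- **(e)** Given any $N\ge2$, $e\ge0$, and $a\ge1$ in unary, compute $a^e\bmod N$.

Part (c) includes Legendre symbols, powering in any explicitly given finite field, and distant terms of linear recurrences modulo $p$.

**Theorem 2.** With $O(n^3)$ bits of advice depending only on $n$, a CL machine computes $a^{-1}\bmod N$ and $a^e\bmod N$ for all $a,e,N<2^n$ with $\gcd(a,N)=1$.

The time-lock puzzle of Rivest, Shamir and Wagner [RSW96] rests on the conjecture that computing $a^{2^T}\bmod N$ takes about $T$ sequential steps when the factors of $N$ are unknown. We need only a much weaker, worst-case statement.

**Hypothesis S.** No family of circuits of size $\mathrm{poly}(n,T)$ and depth $\mathrm{polylog}(n+T)$ computes $a^{2^T}\bmod N$ for all coprime $a,N<2^n$.

**Corollary 3.** Hypothesis S implies CL ⊄ NC, even for nonuniform NC. Unconditionally, if CL is contained in NC, or in polylogarithmic space, then so is primality.

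We do not place integer gcd in CL, and we do not remove the advice from Theorem 2.

### Method

In a *compress-or-random* algorithm [CLMP25], either some block of the catalytic tape is random enough to solve the problem, or every block can be compressed to free space. Typically the compression erases $O(\log n)$ bits that can be recovered from the rest.

Marcussen, Pyne and Rubinfeld [MPR26] instead run a sequential arithmetic coder across a whole block. At each moment the block holds a coded part and an uncoded part, and an invariant keeps their total length within a constant of the original length. We use this principle, rather than their theorem, with Euclid's algorithm as the coder. The required invariant is the one behind the "register sharing" of Proos and Zalka [PZ03].

If two numbers on the tape have a large gcd, the coder compresses them. If their gcd is small, the code reveals Bézout coefficients. So a sequential computation becomes available, but only on numbers that are stored on the tape.

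The main new step transfers this ability to the input. Bézout coefficients let us apply a long chain of homogeneous quadratic maps in place. The coefficients of these maps are arbitrary tape contents, but scaling the argument by $u$ always scales the value by $u^2$. We run the chain twice, once with factors of $u$ inserted, and read $u^e$ from the ratio of the results. This is a multiplicative analogue of comparing two runs by subtraction, as in [CP26]. Multiplying dirty registers by reversible additions is familiar from quantum arithmetic [Gid17].

## 2. Conventions

Logarithms are base 2, and $\operatorname{len}(x)$ is the bit length of $x$. A function of polynomial output length is in CL if each output bit is.

Functions in CL are closed under a constant number of compositions. Each level recomputes bits of its input on demand and has its own part of the catalytic tape. We can also loop over polynomially many independent instances. We use three known results.

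- **(F1)** The sum and product of a list of integers, and integer quotient and remainder, are computable in logspace [HAB02].
- **(F2)** The product of a list of integer matrices, and the characteristic polynomial of an integer matrix, are in uniform $\mathrm{TC}^1$ and hence in CL [BCKLS14].
- **(F3)** Every language in CL ∩ P has a CL machine that runs in polynomial time on every catalytic tape [CLMP25].

Using companion matrices, (F1) and (F2) give sums and products of lists in $(\mathbb Z/N)[X]/(f)$ for monic $f$. The problems of Theorem 1, together with the tests that their inputs are well formed, are in P. By (F3), we may therefore ignore running time.

Call $N$ **$n$-rough** if it has no prime factor at most $n^6$. For such $N$ and $1\le d\le n^6$, exactly one $j\in[0,d)$ makes $(1+jN)/d$ an integer. That integer is an inverse of $d$ modulo $N$. Hence:

- **(F4)** If $N$ is $n$-rough and $1\le d\le n^6$, then $d^{-1}\bmod N$ is computable in logspace.

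The core of the paper is the following statement.

**Proposition 4.** There is a CL algorithm that outputs $u^e$, given:

- $1^n$, an $n$-rough integer $2\le N<2^n$, and an exponent $0\le e<2^n$;
- a monic $f\in(\mathbb Z/N)[X]$ of degree $1\le D\le n$;
- elements $u,u'$ of $S=(\mathbb Z/N)[X]/(f)$ with $uu'=1$.

Sections 3 and 4 prove it. In those sections we assume that $n$ exceeds a suitable constant, which excludes only finitely many inputs.

## 3. Euclid's algorithm as an in-place coder

A *register* consists of $m=2n$ catalytic cells, read as an integer in $[0,2^m)$. A pair of register contents $(x,y)$ is **good** if $x,y>0$ and $\gcd(x,y)\le n^6$. Otherwise it is **bad**.

**Lemma 5.** Suppose two registers hold $x$ and $y$. The following can be done with $O(\log n)$ work space.

1. If $x,y>0$, compute any requested bit of $d=\gcd(x,y)$, or of integers $\rho_0,\tau_0$ with $\rho_0x+\tau_0y=d$, and restore the registers. The integers $\rho_0,\tau_0$ depend only on $x,y$.
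2. If $(x,y)$ is bad, re-encode it in the same $2m$ cells so that the first $2\lceil\log n\rceil+2$ cells are zero. The encoding can be undone in place from those $2m$ cells alone.

*Proof.* Suppose $x,y>0$. Maintain four positive integers $(r,s,\alpha,\beta)$, initially $(x,y,1,1)$. While $r\ne s$, apply
$$
(r,s,\alpha,\beta)\mapsto
\begin{cases}
(r-s,\ s,\ \alpha,\ \alpha+\beta)&\text{if }r>s,\\
(r,\ s-r,\ \alpha+\beta,\ \beta)&\text{if }s>r.
\end{cases}
$$
The process ends with $r=s=d$. The pair $(\alpha,\beta)$ encodes the steps taken so far, and $(r,s)$ is the uncoded part.

*Reversibility.* After a step of the first kind we have $\beta>\alpha$, and after a step of the second kind we have $\alpha>\beta$. Equality holds only at the start. So the current state determines whether there was a previous step and how to undo it.

*Space.* The following relations hold initially and are preserved by both kinds of step:
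$$
\alpha r+\beta s=x+y,\qquad r\equiv\beta x,\quad s\equiv-\alpha x\pmod{x+y}. \tag{1}
$$
In particular $\alpha r,\beta s<2^{m+1}$. Since $\operatorname{len}(a)+\operatorname{len}(b)\le\operatorname{len}(ab)+1$ for positive $a,b$,
$$
\operatorname{len}(r)+\operatorname{len}(s)+\operatorname{len}(\alpha)+\operatorname{len}(\beta)\le 2m+4. \tag{2}
$$
Store the four numbers consecutively in the two registers and $O(1)$ work cells, and keep their lengths on the work tape. A step in either direction consists of one subtraction and one addition. Do the subtraction first, shift the fields to close any gap, and then do the addition. By (2), everything fits.

*Part 1.* At the end of the process, (1) shows that $\kappa=(\beta x-d)/(x+y)$ is an integer. Then
$$(\beta-\kappa)x-\kappa y=d.$$
To read a bit of $d$ or of the final $\beta$, run the process forward, copy the bit, and run it backward. The coefficients $\beta-\kappa$ and $-\kappa$ are logspace functions of $(x,y,\beta,d)$ by (F1).

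*Part 2.* Suppose first that $x,y>0$ and $d>n^6$. Run the process to $(d,d,\alpha,\beta)$ and delete one copy of $d$. Store $d,\alpha,\beta$, their three lengths, and a two-bit case marker, aligned to the right. By (2), this takes at most
$$2m+4-\operatorname{len}(d)+3\lceil\log(m+2)\rceil+2\ \le\ 2m-3\log n+O(1)$$
cells. To decode, duplicate $d$ and run the process backward.

If $x=0$ or $y=0$, store the other number and the case marker, using $m+2$ cells. In each case, fill the unused cells with zeros. For large $n$ there are enough of them. ∎

For a good pair, define
$$\operatorname{Bez}(x,y)=(\rho,\tau)=(d^{-1}\rho_0,\ d^{-1}\tau_0)\bmod N,$$
so that $\rho x+\tau y\equiv1\pmod N$. For a bad pair, define $\operatorname{Bez}(x,y)=(0,0)$. By Lemma 5 and (F4), we can test whether a pair of registers is good and compute any bit of its Bez value, leaving the registers unchanged.

## 4. Proof of Proposition 4

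Write $R=\mathbb Z/N$.

### 4.1 Registers and updates

A register holding $x$ represents the residue $x\bmod N$. Call the register *valid* if $x<N\lfloor 2^m/N\rfloor$. An invalid register has $x>2^m-2^n$, so its top $n$ bits are all ones.

We will use $\mathrm{poly}(n)$ registers, and we first make them all valid by a standard masking step. Choose $\lambda=O(\log n)$ such that $2^\lambda$ exceeds the number of registers. Find a $\lambda$-bit string $\pi$ that is not the top $\lambda$ bits of any register. XOR the complement of $\pi$ into the top $\lambda$ bits of every register. No register now begins with $\lambda\le n$ ones, so all are valid. We keep $\pi$ on the work tape and remove the mask at the very end.

An **update** $x\mathrel{+}=c$, for $c\in[0,N)$, replaces $x$ by
$$N\lfloor x/N\rfloor+((x+c)\bmod N).$$
The increment $c$ may be any CL function of the input, the loop counters, the *other* registers, and the Bez values of pairs of *other* registers.

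To perform an update, first determine whether $(x\bmod N)+c\ge N$. Then add $c$ or subtract $N-c$, one bit at a time, recomputing the bits of this operand as needed. The operand does not depend on $x$, so it is unaffected by the partial changes to $x$.

Updates preserve validity, and the update by $-c\bmod N$ undoes the update by $c$ exactly. Thus every sequence of updates below can be run backward. This holds even when some pairs are bad, because Bez is defined on all pairs.

An element of $S$ occupies $D$ registers, holding its coordinates in the ordered basis $X^{D-1},\dots,X,1$. In particular, the element $1$ has coordinates $(0,\dots,0,1)$.

### 4.2 Finding a witness

Put $k=D+2$. A **witness** for $v\in S^k$ is a vector $\eta\in R^k$ with $\sum_i\eta_iv_i=1$.

Suppose $v$ is stored on the tape as a $k\times D$ matrix $V$ whose $i$th row is $v_i$. The following routine performs Gaussian elimination in place.

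> **Eliminate.** For $j=1,\dots,D$:
>
> Let $c_1,\dots,c_k$ be the current residues in column $j$. Call the registers in positions $(j+1,j)$ and $(j+2,j)$ the $j$th *pivot pair*, and let $(\rho,\tau)$ be their Bez value. Let $E_j$ be the matrix of these successive row operations:
>
> 1. $\mathrm{row}_j\mathrel{+}=(1-c_j)(\rho\,\mathrm{row}_{j+1}+\tau\,\mathrm{row}_{j+2})$.
> 2. $\mathrm{row}_i\mathrel{-}=c_i\,\mathrm{row}_j$ for each $i>j$.
>
> Apply these operations to columns $j+1,\dots,D$ only.

This routine is a sequence of updates. Column $j$ is not changed in step $j$ or in any later step.

**Lemma 6.** From the registers after Eliminate and their Bez values, one can compute in CL the original vector $v$ and a vector $\eta\in R^k$. If all $D$ pivot pairs are good, then $\eta$ is a witness for $v$.

*Proof.* The final column $j$ and its Bez value determine $E_j$ and $E_j^{-1}$. That column equals $E_{j-1}\cdots E_1$ times the original column $j$. So we can recover $V$ by (F2). Let $\eta$ be row $D$ of $E_D\cdots E_1$, which is also computable by (F2).

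Suppose all pivot pairs are good, and put $V_j=E_j\cdots E_1V$. We claim that the first $j$ columns of $V_j$ have ones on the diagonal and zeros below it.

Column $j$ of $V_{j-1}$ is $(c_1,\dots,c_k)$. Since $\rho c_{j+1}+\tau c_{j+2}=1$, the first row operation makes the diagonal entry of this column equal to $1$. The second clears the entries below it. These operations involve only rows $j,\dots,k$, which by induction are zero in the earlier columns. This proves the claim.

Row $D$ of $V_D$ is therefore $(0,\dots,0,1)$. This row is $\eta V$, so $\sum_i\eta_iv_i=1$. ∎

### 4.3 Two runs

Let $e_1\dots e_n$ be the binary digits of $e$, most significant first.

A **block** consists of $n$ disjoint groups of registers, called *stages*. Each stage holds elements $z_h\in S$ and $y_{hij}\in S$, for $h,i,j\in\{1,\dots,k\}$. For $b\in\{0,1\}$, define the following sequence of updates on a block.

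> **Run $b$.** For $t=1,\dots,n$:
>
> Put $(g,g')=(u,u')$ if $b=e_t=1$, and $(g,g')=(1,1)$ otherwise.
>
> If $t=1$, put $v=\eta=(1,0,\dots,0)$. Otherwise let $v,\eta$ be the vectors that Lemma 6 computes from stage $t-1$.
>
> On the registers of stage $t$:
>
> 1. For all $h,i,j$: $\quad y_{hij}\mathrel{-}=g'\,\eta_i\eta_j\,z_h$.
> 2. For all $h$: $\quad z_h\mathrel{+}=g\sum_{i,j}v_iv_j\,y_{hij}$.
> 3. Apply Eliminate to $(z_1,\dots,z_k)$.

The vectors $v$ and $\eta$ are not written down. Their bits are recomputed from the registers of stage $t-1$ whenever needed. This reads no earlier stage, so subroutine calls nest only to constant depth. Hence either run can be executed, forward or backward, with $O(\log n)$ work space.

Both runs are considered from the same initial contents of the block. Call the block **good** if every pivot pair of every stage is good in both runs. Each pivot pair is still present at the end of its run. We can therefore test a block by executing each run, inspecting the pairs, and undoing the run.

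Let $v^{t,b}\in S^k$ be the value of $(z_1,\dots,z_k)$ in stage $t$ of run $b$, just before step 3. Let $\eta^{t,b}$ be the corresponding vector from Lemma 6. Put $v^{0,b}=\eta^{0,b}=(1,0,\dots,0)$.

**Lemma 7.** For a good block,
$$u^e=\sum_{i=1}^k\eta^{n,0}_i\,v^{n,1}_i. \tag{3}$$

*Proof.* Fix a stage $t$. Let $\bar z_h$ and $\bar y_{hij}$ be its initial values, which are the same in both runs. Define $Q_t:S^k\to S^k$ by
$$Q_t(v)_h=\sum_{i,j}v_iv_j\,\bar y_{hij}.$$
Since $S$ is commutative, $Q_t(cv)=c^2Q_t(v)$ for all $c\in S$.

In either run, the vector $\eta$ used in stage $t$ is a witness for $v$. This is immediate for $t=1$, and follows from Lemma 6 for $t>1$. After steps 1 and 2 we therefore have
$$
z_h=\bar z_h+g\,Q_t(v)_h-gg'\Big(\sum_i\eta_iv_i\Big)^2\bar z_h=g\,Q_t(v)_h .
$$
Thus
$$v^{t,0}=Q_t(v^{t-1,0}),\qquad v^{t,1}=u^{e_t}Q_t(v^{t-1,1}).$$
Put $s_0=0$ and $s_t=2s_{t-1}+e_t$. By induction and homogeneity, $v^{t,1}=u^{s_t}v^{t,0}$. Finally, $s_n=e$, and $\eta^{n,0}$ is a witness for $v^{n,0}$. This gives (3). ∎

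### 4.4 Compress or compute

Allocate $n^3$ blocks and make all their registers valid. To compute a requested bit of $u^e$, test each block in turn.

**Case 1: some block is good.** Fix the first good block. We can obtain any bit of $\eta^{n,0}$ or $v^{n,1}$ by executing the relevant run, applying Lemma 6 to stage $n$, and undoing the run. The right side of (3) is a CL function of these bits, so we evaluate it by composition.

**Case 2: no block is good.** Compress each block as follows.

1. Find $(b,t,j)$ such that pivot pair $j$ of stage $t$ is bad in run $b$.
2. Execute run $b$.
3. Move the two registers of this pair to the front of the block, preserving the order of the other registers.
4. Encode the pair by Lemma 5(2).
5. Write $(b,t,j)$ into $2\lceil\log n\rceil+1$ of the zero cells, leaving the first cell zero.

All five steps can be undone from the contents of the block alone. Nothing about a compressed block has to remain on the work tape.

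The first cells of the blocks now form $n^3$ clean bits. Ordinary square-and-multiply in $S$ uses $O(n^2)$ bits of space. Run it in these cells, save the requested output bit, and reset the cells to zero. Then decompress every block.

In both cases we finish by removing the mask $\pi$. The tape is restored and the output is correct for every initial tape. This proves Proposition 4. ∎

## 5. Inversion, matrix powers and primality

Proposition 4 needs the inverse of the base, so computing $a^{-1}$ as $a^{p-2}$ would be circular. Instead we put $a$ into the defining polynomial of a ring in which $X$ has an obvious inverse.

**Lemma 8.** Let $p$ be an odd prime and let $a\in\mathbb F_p\setminus\{0,4\}$. Put
$$H=X^2+(a-2)X+1,\qquad F=(X-1)^2H.$$
The coefficient of $X^3$ in $X^{p^2-1}\bmod F$ is $-a^{-1}$.

*Proof.* The discriminant of $H$ is $a(a-4)\neq0$. Also $H(0)=1$ and $H(1)=a\ne0$. So $(X-1)H$ has three distinct roots in $\mathbb F_{p^2}^{*}$, and
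$$X^{p^2-1}-1=(X-1)HW$$
for some $W\in\mathbb F_p[X]$. Differentiating and setting $X=1$ gives $-1=aW(1)$. Since $W\equiv W(1)\pmod{X-1}$,
$$X^{p^2-1}\equiv1+W(1)(X-1)H\pmod F.$$
The right side is a cubic with leading coefficient $W(1)=-a^{-1}$. ∎

**Lemma 9.** For each of the following tasks, there is a CL algorithm that takes any $N\ge2$ and either performs the task or correctly reports that $N$ is composite.

1. Given $a\not\equiv0\pmod N$, compute $a^{-1}\bmod N$.
2. Given a $D\times D$ integer matrix $A$ and $e\ge0$, compute $A^e\bmod N$.

*Proof.* Take $n=2\operatorname{len}(N)\ge4$ for task 1, and $n=\max\{2\operatorname{len}(N),D,\operatorname{len}(e)\}$ for task 2. Trial divide by the integers up to $n^6$, and report "composite" if a nontrivial divisor is found. Otherwise $N$ is either a prime at most $n^6$ or an $n$-rough integer.

*Task 1.* If $N$ is a small prime, search exhaustively. Suppose $N$ is $n$-rough. If $a\equiv4$, output $((N+1)/2)^2\bmod N$.

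Otherwise form the polynomial $F$ of Lemma 8 over $\mathbb Z/N$. Since $F(0)=1$, the polynomial $(1-F)/X$ is an inverse of $X$ modulo $F$. Compute $X^{N^2-1}\bmod F$ by Proposition 4, and let $c$ be minus its $X^3$ coefficient. If $ac\equiv1\pmod N$, output $c$. If not, $N$ is composite by Lemma 8.

*Task 2.* If $e<D$, use (F2). Otherwise let $\chi$ be the characteristic polynomial of $A$ modulo $N$. By Cayley–Hamilton and (F2), it suffices to compute $X^e\bmod\chi$.

Suppose $N$ is $n$-rough. Write $\chi=X^jf$ with $f(0)\ne0$ in $\mathbb Z/N$. If $f=1$, then $X^e\equiv0$. Otherwise use task 1 to invert $f(0)$, or to learn that $N$ is composite. Writing $f=f(0)+Xf_1$, the polynomial $-f(0)^{-1}f_1$ is an inverse of $X$ modulo $f$. Proposition 4 gives $w=X^{e-j}\bmod f$, and $X^e\equiv X^jw\pmod\chi$.

Suppose $N$ is a small prime. Here we follow Fich and Tompa [FT88]. The map $\Phi(w)=w^N$ on $\mathbb F_N[X]/(\chi)$ is linear. Its matrix is computable by (F2), because $N\le n^6$. Write $e=\sum_i d_iN^i$ with $0\le d_i<N$. Then $X^e=\prod_i\Phi^i(X)^{d_i}$, which is computable by (F1) and (F2). ∎

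Taking $N$ prime proves **Theorem 1(b) and (c)**.

For primality we use the following standard form of the criterion of Agrawal, Kayal and Saxena ([AKS04]; see [CrP05, §4.5]).

> **AKS criterion.** Suppose $N\ge2$ is not a perfect power and has no prime factor at most $r$. Suppose the multiplicative order of $N$ modulo $r$ exceeds $(\log N)^2$. Then $N$ is prime if and only if
> $$(X+a)^N\equiv X^N+a\pmod{N,\ X^r-1}\qquad\text{for all }0\le a\le r.$$

The usual statement tests only $a\le\sqrt{\varphi(r)}\log N$. That bound is less than $r$, and a prime satisfies the congruence for every $a$.

**Proof of Theorem 1(a).** Let $N\ge2$ and $n=\operatorname{len}(N)$. Trial division settles the question if $N$ has a prime factor at most $n^5$, so assume it has none.

*Perfect powers.* Write $N=2^n(1-z)$ with $0<z\le1/2$. For each $2\le b\le n$, put $j=\lceil n/b\rceil$ and $\gamma=j-n/b\in[0,1)$. Then
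$$N^{1/b}=2^j\,(1-\tfrac12)^{\gamma}\,(1-z)^{1/b}.$$
Both binomial series have coefficients of absolute value at most $1$. Truncating each after $n+5$ terms changes it by at most $2^{-n-4}$, so we obtain $N^{1/b}$ with error less than $1/2$. By (F1), we can evaluate this approximation, round it, and compare its $b$th power with $N$ in logspace. Reject if $N$ is a perfect power.

*Choosing $r$.* By the standard bound $\operatorname{lcm}(1,\dots,M)\ge 2^M$ for $M\ge7$,
$$\prod_{i=1}^{n^2}(N^i-1)<2^{n^5}\le\operatorname{lcm}(1,\dots,n^5).$$
So some $r\le n^5$ does not divide the product on the left. This $r$ is coprime to $N$, and the order of $N$ modulo $r$ exceeds $n^2$. We can find an $r\le n^5$ with this order property by exhaustive search in logspace.

*The congruences.* For each $a\le r$, apply Lemma 9(2), with exponent $N$, to the $r\times r$ matrix of multiplication by $X+a$ modulo $X^r-1$. Reject if the algorithm reports that $N$ is composite. Otherwise read off $(X+a)^N$ and compare it with $X^{N\bmod r}+a$. Accept exactly when all the congruences hold. ∎

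## 6. Composite moduli, and CL versus NC

**Proof of Theorem 1(d) and (e).** Let $n$ be the input length. By trial division, write $N=N_1\prod Q$. Here $N_1$ is $n$-rough, and $Q=\ell^{\nu}$ ranges over the maximal prime powers dividing $N$ with $\ell\le n^6$.

Suppose $N_1>1$. We have an inverse of $a$ modulo $N_1$: it is given in (d), and (F4) supplies it in (e). Proposition 4 with $f=X$ computes $a^e\bmod N_1$.

For each $Q=\ell^\nu$ we use a binomial expansion; compare [vzG87]. If $\ell\mid a$, then $a^e\equiv a^{\min(e,\nu)}\pmod Q$. Otherwise write $e=q(\ell-1)+s$ with $0\le s<\ell-1$, and write $a^{\ell-1}=1+\ell c$. Then
$$
a^e\equiv a^s\sum_{i<\nu}\binom qi(\ell c)^i\pmod Q. \tag{4}
$$
Both expressions are computable in logspace by (F1).

It remains to combine the residues. The Chinese remainder idempotent for $Q$ is
$$\epsilon_Q=(N/Q)\cdot\big((N/Q)^{\varphi(Q)-1}\bmod Q\big),$$
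which is computable by (4). The idempotent for $N_1$ is $1-\sum_Q\epsilon_Q$. Multiply each residue by its idempotent and sum modulo $N$. ∎

**Proof of Theorem 2.** By Theorem 1(d), it suffices to compute $a^{-1}\bmod N$. Moduli below an absolute constant are handled by exhaustive search.

For larger $N<2^n$, Chebyshev's bound gives at least $cN/n$ primes that are less than $N$ and do not divide $N$, for an absolute constant $c>0$. Call $h$ *useful* for $(a,N)$ if $ah\bmod N$ is such a prime.

Let $h$ be uniform in $[0,2^n)$. Every residue of $h$ modulo $N$ has probability at least $1/(2N)$, and multiplication by $a$ permutes the residues. So $h$ is useful with probability at least $c/(2n)$. There are fewer than $4^n$ pairs $(a,N)$. By a union bound, some list of $O(n^2)$ values of $h$ contains a useful value for every coprime pair under consideration. This list is the advice.

Find the first useful $h$ using Theorem 1(a), and let $P=ah\bmod N$. Compute $w=N^{-1}\bmod P$ by Theorem 1(b). Then $(1-wN)/P$ is an integer, and it is an inverse of $P$ modulo $N$. Therefore
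$$a^{-1}\equiv h\,(1-wN)/P\pmod N. \qquad ∎$$

**Proof of Corollary 3.** Regard the advice in Theorem 2 as part of the input, and output $0$ if the list contains no useful value. The output bits of this algorithm form a language in CL.

Suppose CL is contained in nonuniform NC. Then this language has circuits of polynomial size and polylogarithmic depth. Hardwire the exponent $e=2^T$ and the advice for length $n+T+1$. The resulting circuits contradict Hypothesis S.

The second assertion follows from Theorem 1(a). ∎

The language in this proof is also in P. By (F3), Hypothesis S therefore implies that even polynomial-time CL is not contained in NC.
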